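\documentclass[12pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,esint}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{claim}{Claim}[section]
\numberwithin{equation}{section}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\Ng}{\mathcal{N}}
\newcommand{\nn}{\mathbf{n}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Circle symmetry of steady Ricci solitons]{Circle symmetry of four-dimensional steady Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every simply connected four-dimensional steady gradient Ricci soliton with non-negative sectional curvature admits an effective isometric circle action. Nothing is assumed about volume growth, curvature decay, the geometry at infinity, or critical points of the potential. This establishes the continuous part of the $O(2)$-symmetry conjecture of Chan--Lai--Lee in dimension four. The new case is that of collapsed solitons.

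The proof rests on a criterion valid in all dimensions: a continuous family of short geodesic loops in the region of small curvature forces the existence of a Killing field. The criterion needs no model for the region of large curvature.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Symmetry of steady solitons}
A steady gradient Ricci soliton is a complete Riemannian manifold $(M^n,g)$ with a function $f$ such that
\[
\Ric=\nabla^2f .
\]
It generates an eternal self-similar Ricci flow, and such flows model slowly forming singularities. A basic step in their classification is to show that non-negative curvature forces symmetry.

The cigar and the Bryant soliton are rotationally symmetric. Brendle \cite{Bre} showed that the Bryant soliton is the only non-flat, non-collapsed example in dimension three. Lai \cite{Lai1} constructed collapsed examples, the flying wings, and then proved that every three-dimensional steady gradient soliton with positive curvature is $O(2)$-symmetric \cite{Lai2}. In higher dimensions there are many more examples \cite{AC,CCL,CLL,Lai1}. In particular, Chan--Lai--Lee \cite{CLL} constructed an $(n-2)$-parameter family with non-negative curvature operator for each $n\geq4$. They conjectured that every steady gradient soliton with positive curvature operator is $O(2)$-symmetric.

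In dimension four the non-collapsed case was recently settled. Fang \cite{Fang1} proved $O(3)$-symmetry when the curvature operator is positive. Deng \cite{Deng} showed that a $\kappa$-non-collapsed steady gradient soliton with non-negative sectional curvature is, up to scaling, $\R^4$, $\R\times\mathrm{Bry}^3$, $\mathrm{Bry}^4$, or one of Lai's $\mathbb Z_2\times O(3)$-symmetric solitons; see also \cite{Fang2}. These works start from the fact that the soliton is modeled at infinity on round cylinders and Bryant solitons. Collapsed solitons have no such description. They include the generic members of the family in \cite{CLL} and the K\"ahler solitons in \cite{AC,CCL}.

Our main result needs no non-collapsing assumption.

\begin{thm}\label{thm:main}
Every simply connected four-dimensional steady gradient Ricci soliton with non-negative sectional curvature admits an effective isometric circle action.
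\end{thm}

The non-collapsed case is quoted from \cite{Deng}. What we prove is the collapsed case, and our proof of it does not depend on \cite{Deng,Fang1,Fang2}.

A circle is the largest connected group that can be guaranteed. Indeed, \cite[Theorem 1.1]{CLL} gives four-dimensional examples whose Ricci eigenvalues at the critical point of $f$ satisfy $0<\lambda_1<\lambda_2<\lambda_3=\lambda_4$, so that their isometry groups are one-dimensional. All the solitons of that theorem have a repeated eigenvalue. In dimension four this cannot be avoided.

\begin{cor}\label{cor:eig}
On a four-dimensional steady gradient Ricci soliton with $\sec\geq0$ and $\Ric>0$, the Ricci tensor has a repeated eigenvalue at any critical point of $f$.
\end{cor}

Theorem~\ref{thm:main} gives the identity component of the conjectured group, under a weaker curvature assumption than the one in the conjecture. We do not produce a reflection, and so we do not prove the conjecture as literally stated. For $n\geq5$ we obtain only the conditional result below.

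\subsection{Killing fields from short loops}
For $r>0$ let
\[
\Omega_r:=\{x\in M:\ R\leq r^{-2}\text{ on }B(x,r)\}.
\]
A \emph{loop field} on a subset of $M$ is a continuous, nowhere vanishing vector field $Z$ with $\exp_xZ(x)=x$. In other words, it is a continuous family of geodesic loops. We write $\|Z\|=\sup|Z|$.

\begin{thm}\label{thm:loops}
Let $(M^n,g,f)$ be a steady gradient Ricci soliton with $\sec\geq0$ and $\Ric>0$. Let $p\in M$ and $0<\alpha<\beta<\frac12$. Suppose that, for a sequence of numbers $D\to\infty$, the set $\Omega_{D^\beta}\cap B(p,D)$ carries a loop field with $\|Z\|\leq D^\alpha$. Then $(M,g)$ admits an effective isometric circle action.
\end{thm}

\textit{Sketch of Theorem~\ref{thm:loops}:}
A short loop is an isometry of a local cover which is close to the identity. Its logarithm is a Killing field up to an error smaller than any prescribed power of $D$. We construct it by the interpolation method of Gelfreich--Vieiro \cite{GV}. The heat flow extends it to a vector field $X$ on $M$. As in the work of Brendle \cite{Bre} and Lai \cite{Lai2}, the tensor $h=\Lie_Xg$ then solves the Lichnerowicz equation up to a small error.

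When $\sec\geq0$, the norm of $h$ is a subsolution of a heat equation with potential $R$. This fact underlies the stability theorem in \cite{CLL}, and Fang \cite{Fang1} obtained his Killing fields by showing that integrable solutions of the Lichnerowicz equation vanish. In our situation, however, $h$ is not known to be small in the region of large curvature. Along an edge modeled on $\R^{n-2}\times\mathrm{Cigar}$ the $L^1$ norm need not dissipate at all.

We show that the dissipation of the trace norm of $h$ controls everything except $\tr h=2\dv X$. The remaining term can be tested against solutions of the heat equation. These are almost constant along the short loops, and hence along $X$. It follows that $h$ is small everywhere.

\textit{Sketch of Theorem~\ref{thm:main}:}
We study the level sets of $f$ near the centers of the heat kernel. On a collapsed soliton they collapse with bounded curvature, and we show that they do so at a polynomial rate. This yields loops that are short enough for Theorem~\ref{thm:loops}, with one possible exception: the level sets might resemble the quotient of $\R^3$ by a screw motion at every large scale. We exclude this by applying Petrunin's integral curvature estimate \cite{Pet} in an infinite cyclic cover. Petrunin's estimate was brought to the stability problem in \cite{CLL}, and local covers were used to bound curvature in \cite{Lai2}. Finally we continue the loops from one large scale to the whole region of small curvature.

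\section{Preliminaries: heat flow on steady solitons}\label{sec:pre}

Until the proof of Theorem~\ref{thm:main}, $(M^n,g,f)$ is a steady gradient soliton with $\sec\geq0$ and $\Ric>0$. We fix $p\in M$ and normalize so that $f(p)=0$ and $R+|\nabla f|^2=1$. Rescaling does not affect the hypothesis of Theorem~\ref{thm:loops}, after a slight increase of $\alpha$ and $\beta$. Put $\Delta_{\pm f}=\Delta\pm\nabla_{\nabla f}$. Then
\begin{equation}\label{eq:id}
\Delta f=R,\qquad \Delta_ff=1,\qquad \nabla R=-2\Ric(\nabla f),\qquad \Delta_fR=-2|\Ric|^2 .
\end{equation}
Since $\sec\geq0$, we also have
\begin{equation}\label{eq:sec}
\Ric\leq\tfrac12Rg,\qquad 2|\Ric|^2\leq R^2,\qquad |\nabla R|\leq R,\qquad|\Rm|\leq CR .
\end{equation}
For a vector field $X$ and $h=\Lie_Xg$ we have the identities
\begin{equation}\label{eq:lich}
\begin{aligned}
\Delta_fX&=\dv h-\tfrac12\nabla\tr h+h(\nabla f)-\nabla(Xf),\\
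\Lie_{\Delta_fX}\,g&=\Delta_fh+2\Rm(h),
\end{aligned}
\end{equation}
where $\Rm(h)_{ij}=R_{ikjl}h_{kl}$; see \cite[Section 4]{Bre}.

Since $f$ is strictly convex, the soul of $M$ is a point. Hence $M$ is diffeomorphic to $\R^n$, and its injectivity radius is at least $1$ by \cite{Sha}. Since $M$ contains no line, its isometry group is compact \cite{CG}. So a non-zero Killing field yields an effective isometric circle action.

Let $\Phi_t$ be the flow of $\nabla f$, so that $g(t)=\Phi_{-t}^*g$ is a Ricci flow. For $t\geq0$ the map $\Phi_t$ expands distances and decreases $R$. Therefore $\Phi_t(\Omega_r)\subset\Omega_r$. If $x\in\Omega_r$, the curvature of $g(t)$ is $O(r^{-2})$ on $B(x,r)$ for all $t\leq0$. By Shi's estimates, $|\nabla^j\Rm|\leq C_jr^{-2-j}$ on $B(x,r/2)$. Note that $\Omega_1=M$.

Let $P_t=e^{t\Delta_f}$ and $Q_t=e^{t\Delta_{-f}}$. The corresponding Bakry--\'Emery tensors are $0$ and $2\Ric$. Thus \cite{BGL}
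\begin{equation}\label{eq:BE}
|\nabla P_t\varphi|\leq P_t|\nabla\varphi|,\qquad 2t|\nabla Q_t\varphi|^2\leq Q_t(\varphi^2).
\end{equation}
We also let $P_t$ act on vector fields, where $|P_tX|\leq P_t|X|$. The adjoint of $P_t$ for the Riemannian volume is $P_t^*=e^{t(\Delta_{-f}-R)}$. Integrals are taken with respect to that volume unless another measure is indicated.

Write $P_t\varphi(x)=\int\varphi\,d\nu_{x,t}$ and $d\nu_{x,t}=K\,d\!\vol$. Up to the isometry $\Phi_t$, this is the conjugate heat kernel of $g(\cdot)$ based at $(x,0)$. We use the following standard facts about Ricci flows of bounded curvature \cite{Bam,HN}. First,
\begin{equation}\label{eq:fisher}
\int\big(|\nabla\log K|^2+R\big)\,d\nu_{x,t}\leq\frac n{2t}.
\end{equation}
Second, there are \emph{centers} $z_t(x)$, with $z_0(x)=x$, such that
\begin{equation}\label{eq:conc}
\nu_{x,t}\big(M\setminus B(z_t(x),\rho\sqrt t)\big)\leq Ce^{-\rho^2/C}\qquad\text{for all }\rho>0 .
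\end{equation}

\begin{lma}\label{lma:center}
There is $C=C(n)$ such that for all $x,y\in M$, $t>0$ and $s\geq0$:
\begin{enumerate}
\item[(a)] $d(z_{s+t}(x),z_t(y))\leq d(z_s(x),y)+C\sqrt{s+t}$;
\item[(b)] $|f(z_t(x))-f(x)-t|\leq C\sqrt t$;
\item[(c)] $R(y)\leq Ct^{-1}\big(1+t^{-1}d^2(y,z_t(x))\big)$;
\item[(d)] if $x\in\Omega_r$, then $d(z_t(x),\Phi_t(x))\leq C(r+t/r)$.
\end{enumerate}
\end{lma}

\begin{proof}
By \eqref{eq:conc}, $|P_t\varphi(x)-\varphi(z_t(x))|\leq C\sqrt t$ for every $1$-Lipschitz $\varphi$. By \eqref{eq:BE}, $P_t\varphi$ is again $1$-Lipschitz. This gives (a), and (b) follows from $P_tf=f+t$.

The flow satisfies the trace Harnack inequality, because by \eqref{eq:id}
\[
\partial_tR+2\langle\nabla R,V\rangle+2\Ric(V,V)=2\Ric(V-\nabla f,V-\nabla f)\geq0 .
\]
Let $\ell$ be the reduced distance based at $(x,0)$, evaluated at time $-t$. By \cite[Section 7.2]{Per}, $|\nabla\ell|^2+R\leq C\ell/t$. Integrating \cite[(7.15)]{Per} against the conjugate heat kernel gives $\int\ell\,d\nu_{x,t}\leq n/2$. As $\sqrt\ell$ is $Ct^{-1/2}$-Lipschitz, we obtain
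\begin{equation}\label{eq:ell}
\ell(y)\leq C\big(1+t^{-1}d^2(y,z_t(x))\big),
\end{equation}
and (c) follows.

For (d), \cite[Lemma 8.3(a)]{Per} gives $(\partial_t-\Delta)d_{g(t)}(x,\cdot)\geq-C/r$ for $t\leq0$, at points of distance at least $r$ from $x$. Modify the distance function on the $2r$-ball so that it is constant on the $r$-ball, and integrate against the conjugate heat kernel. This gives $\int d(\Phi_t(x),\cdot)\,d\nu_{x,t}\leq C(r+t/r)$, which implies (d).
\end{proof}

Fix a smooth function $\varrho$ for which $|\varrho-d(p,\cdot)|$, $|\nabla\varrho|$ and $|\nabla^2\varrho|$ are bounded.

\begin{lma}\label{lma:weight}
Let $T\geq1$ and $w=e^{-\varrho/T}$. For $0\leq t\leq T$ and $j=1,2$,
\[
P_t(w^j)+Q_t(w^j)\leq Cw^j,\qquad P_t^*w\leq Cw,\qquad P_t^*(w/R)\leq Cw/R ,
\]
with $C$ independent of $T$. Moreover $\int_0^tP_s^*1\,ds\leq\min\{t,\sqrt{t/R}\}$ for all $t>0$.
\end{lma}

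\begin{proof}
We have $|\Delta_{\pm f}w^j|\leq CT^{-1}w^j$. By \eqref{eq:id} and \eqref{eq:sec},
\[
\Delta_{-f}R^{-1}=\frac{2|\Ric|^2-4\Ric(\nabla f,\nabla f)}{R^2}+\frac{8|\Ric(\nabla f)|^2}{R^3}\leq1 .
\]
So $(\Delta_{-f}-R)R^{-1}\leq0$. Since $|\nabla R|\leq R$, also $(\Delta_{-f}-R)(w/R)\leq CT^{-1}w/R$. The displayed estimates follow by comparison, and so does $P_s^*R^{-1}\leq R^{-1}$.

Since $\partial_sP_s^*1=-P_s^*R$, we have $P_s^*1\leq1$ and $\int_0^\infty P_s^*R\,ds\leq1$. The last assertion now follows from $P_s^*1\leq(P_s^*R)^{1/2}(P_s^*R^{-1})^{1/2}$.
\end{proof}

\begin{lma}\label{lma:hess}
If $\varphi$ is bounded and Lipschitz, then
\[
|\nabla^2P_t\varphi|^2\leq C(t^{-1}+R)\,P_t|\nabla\varphi|^2.
\]
\end{lma}

\begin{proof}
Let $H_t=\nabla^2P_t\varphi$. The operator $\Delta_f$ commutes with the gradient, so \eqref{eq:lich} gives $(\partial_t-\Delta_f)|H|\leq CR|H|$. Hence for $0<s<t$,
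\[
|H_t|\leq P_s|H_{t-s}|+C\int_0^tP_{s'}\big(R|H_{t-s'}|\big)\,ds' .
\]
Bochner's formula gives $2\int_0^tP_s|H_{t-s}|^2ds\leq P_t|\nabla\varphi|^2$. The inequality $\Delta_fR\leq-\frac2nR^2$ gives $\int_0^\infty P_s(R^2)\,ds\leq\frac n2R$. Now average over $s$ and apply the Cauchy--Schwarz inequality.
\end{proof}

\section{Approximate Killing fields from short loops}\label{sec:approx}

Let $x\in\Omega_r$. A loop at $x$ of length less than $r/2$ lifts under $\exp_x$ to a path from $0$ to a vector $Z$ with $\exp_xZ=x$. We call $Z$ the \emph{tightening} of the loop. It depends continuously on the loop, and $|Z|$ is at most the length of the loop.

By the inverse function theorem, two continuous solutions of $\exp_xZ=x$ of this size which agree at one point of a connected set agree everywhere on it. We refer to this as \emph{unique continuation}. In particular, in a connected family of short loops either all tightenings vanish or none does.

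Fix an integer $m$. Let $c_1,\dots,c_m$ be the constants for which $q'(0)=\sum_jc_j(q(j)-q(0))$ whenever $q$ is a polynomial of degree at most $m$. For a general smooth $q$, Taylor's theorem gives
\begin{equation}\label{eq:interp}
q'(0)=\sum_{j=1}^mc_j\big(q(j)-q(0)\big)+O\Big(\sup_{[0,m]}|q^{(m+1)}|\Big).
\end{equation}
Given a loop field $Z$, let $Z_j$ be the tightening of its $j$-th iterate, and set $Y=\sum_jc_jZ_j$. This is an intrinsic version of the interpolating vector field of \cite{GV}.

\begin{lma}\label{lma:interp}
Let $r\geq1$ and $x\in\Omega_r$. Let $Z$ be a loop field on $B(x,r)$ with $\|Z\|\leq\e r$, where $\e\leq\e(m,n)$. Then on $B(x,r/10)$ we have $|Y|\geq1$, $|Y|+|\nabla Y|+|\nabla^2Y|\leq C_mr$, and
\[
|\Lie_Yg|+|\Delta_fY|\leq C_m\e^{m+1},\qquad |Y\psi|\leq C_m\e^{m+1}\sum_{j\leq m+1}r^j\sup_{B(x,r/2)}|\nabla^j\psi|
\]
for every smooth function $\psi$.
\end{lma}

\begin{proof}
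Rescale $g$ by $r^{-2}$ and pull back by $\exp_x$ to the ball of radius $\frac12$ in $T_xM$. In these coordinates the metric and $(f-f(x))/r$ are bounded in every $C^j$ norm. Below, $O(\cdot)$ refers to every $C^j$ norm on a slightly smaller ball.

The lift of $Z$ defines a map $\gamma(y)=\exp_yZ(y)$ which commutes with the projection to $M$. So $\gamma$ preserves every tensor pulled back from $M$. It is an isometry with displacement at most $\e$, and an isometry is determined by its $1$-jet. Hence $\gamma=\mathrm{id}+O(\e)$.

Let $\phi^V_t$ denote the flow of a vector field $V$. Define $V_1=\gamma-\mathrm{id}$ and $V_{j+1}=V_j+\gamma-\phi_1^{V_j}$. If $V=O(\e)$ and $W=O(\e^{j+1})$, then $\phi_1^{V+W}=\phi_1^V+W+O(\e^{j+2})$. By induction, $V:=V_m$ satisfies $V=O(\e)$ and $\phi_j^V=\gamma^j+O(\e^{m+1})$ for $1\leq j\leq m$.

Applying \eqref{eq:interp} to $q(t)=\exp_y^{-1}\phi_t^V(y)$ gives $Y=V+O(\e^{m+1})$. Applying it to $q(t)=(\phi_t^V)^*A$, for a $\gamma$-invariant tensor $A$, gives $\Lie_YA=O(\e^{m+1})$. The $C^0$ bound here involves only $m+1$ derivatives of $A$. Take $A$ to be the metric, $(f-f(x))/r$ and $\psi$. Scaling back and using \eqref{eq:lich} gives the upper bounds.

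Finally $Z_j=jZ+O(\e|Z|)$ pointwise, and $\sum_jjc_j=1$. So $|Y|\geq\frac12|Z|\geq1$ in the original metric.
\end{proof}

For the rest of this section and the next, assume the hypothesis of Theorem~\ref{thm:loops}. Fix $2\beta<a_1<a_2<a_3<1$ and put
\[
r=D^\beta,\qquad\tau=D^{a_1},\qquad\sigma=D^{a_2},\qquad T=D^{a_3},\qquad w=e^{-\varrho/T}.
\]
Constants do not depend on $D$. The symbol $\Ng$ stands for a \emph{negligible} quantity, meaning one bounded by $C_mD^{-N(m)}$, where $N(m)\to\infty$ as $m\to\infty$. For example, $\int_{M\setminus B(p,D/3)}w=\Ng$.

\begin{prop}\label{prop:X}
There is a smooth vector field $X$ on $M$ such that, with $h=\Lie_Xg$:
\begin{enumerate}
\item[(i)] $|\nabla^jX|\leq C_jD$ for all $j$, and $|X|\geq\frac12$ at some point of $B(p,C\tau)$;
\item[(ii)] $\int\big(|\Delta_fX|+|\nabla\Delta_fX|\big)w=\Ng$;
\item[(iii)] $\int_\tau^{2\tau}\!\int w\,P_t|h|\,dt=\Ng$;
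\item[(iv)] $\int P_\tau|X(P_\tau\varphi)|=\Ng$ whenever $|\varphi|+|\nabla\varphi|\leq w$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $G=\Omega_{4r}\cap B(p,3D/4)$. Let $x\in B(p,D/2)$ and $\tau/2\leq t\leq3\tau$. By Lemma~\ref{lma:center}(c), and (d) with $r=1$, the ball $B(z_t(x),\sqrt t\log D)$ lies in $G$. So by \eqref{eq:conc},
\begin{equation}\label{eq:typical}
\nu_{x,t}(M\setminus G)=\Ng .
\end{equation}

Lemma~\ref{lma:interp} applies around each point of $G$ with $\e=D^{\alpha-\beta}$. Multiply $Y$ by a cutoff function with bounded derivatives, equal to $1$ near $G$ and supported in the unit neighborhood of $G$. Call the result $Y_0$. Then $|\Lie_{Y_0}g|+|\Delta_fY_0|$ is negligible on $G$ and at most $CD$ elsewhere. Define
\[
X=P_\tau Y_0,\qquad W=X-Y_0=\int_0^\tau P_s\Delta_fY_0\,ds .
\]
The derivative bounds in (i) follow from interior estimates. By \eqref{eq:typical}, $P_t\Delta_fY_0$ is negligible on $B(p,D/2)\times[\tau/2,\tau]$. Since $\Delta_fX=P_\tau\Delta_fY_0$, interior estimates give (ii).

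On $B(p,D/2)$, for $\tau\leq t\leq2\tau$, we have
\begin{equation}\label{eq:W}
P_t|W|\leq\int_0^\tau P_{t+s}|\Delta_fY_0|\,ds=\Ng .
\end{equation}
Evaluate this at $p$ and use $|Y_0|\geq1$ on $G$. This gives the rest of (i). Next, integrate
\[
\partial_tP_t|W|^2=2P_t\big(|\nabla W|^2+\langle W,\Delta_fW\rangle\big)
\]
and use \eqref{eq:W}. We find $\int_\tau^{2\tau}P_t|\nabla W|^2dt=\Ng$, and hence $\int_\tau^{2\tau}P_t|h|\,dt=\Ng$, on $B(p,D/2)$. This proves (iii).

For (iv), note that $(P_t\varphi)\circ\Phi_{\tau-t}$ is a bounded solution of the heat equation of $g(t-\tau)$, and that $r^2\leq\tau$. Interior estimates give $|\nabla^jP_\tau\varphi|\leq C_jr^{-j}$ within distance $r$ of $G$. So $Y_0(P_\tau\varphi)$ is negligible on $G$ by Lemma~\ref{lma:interp}. By \eqref{eq:typical} and \eqref{eq:W}, $P_\tau|X(P_\tau\varphi)|$ is negligible on $B(p,D/2)$. Elsewhere it is at most $CDw$.
\end{proof}

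\section{An $L^1$ estimate for the Lichnerowicz equation}\label{sec:L1}

\subsection{Dissipation of the trace norm}
For a symmetric tensor $h$ with eigenvalues $\lambda_j$, put
\[
|h|_1=\sum_j|\lambda_j|,\qquad u=\tr h,\qquad e=Ru-2\langle\Ric,h\rangle .
\]

\begin{lma}\label{lma:diss}
If $\Delta_fh+2\Rm(h)=F$, then $(\Delta_f+R)u=e+\tr F$, and
\[
(\Delta_f+R)|h|_1\geq\max\Big\{|e|,\ \frac R{2n}\big(|h|_1-|u|\big)\Big\}-|F|_1
\]
in the barrier sense, hence in the sense of distributions.
\end{lma}

\begin{proof}
The first identity is the trace of the equation. At a given point, diagonalize $h$. Let $K_{ij}\geq0$ be the sectional curvatures of the eigenframe, with $K_{jj}=0$. Choose signs $s_j=\pm1$ with $s_j\lambda_j=|\lambda_j|$, and extend $S=\mathrm{diag}(s_j)$ by radial parallel transport. Then $\langle S,h\rangle$ is a lower barrier for $|h|_1$. At the point, $(\Delta_f+R)\langle S,h\rangle=\mathcal D+\langle S,F\rangle$, where
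\[
\mathcal D=\sum_j|\lambda_j|\Big(R-2R_{jj}+2\sum_iK_{ij}(1-s_is_j)\Big).
\]
Here $R-2R_{jj}$ is twice the sum of $K_{ab}$ over the pairs $a<b$ that do not contain $j$. So every term is non-negative, and $\mathcal D\geq|\sum_j\lambda_j(R-2R_{jj})|=|e|$.

If $h$ is semidefinite, then $|h|_1=|u|$. Otherwise let $\lambda_j>0>\lambda_l$ be the extreme eigenvalues, and let $\mu=\min\{\lambda_j,|\lambda_l|\}$. Every pair $a<b$ omits $j$, omits $l$, or equals $\{j,l\}$. The terms of index $j$ and $l$ therefore give $\mathcal D\geq\mu R$. Finally $|h|_1-|u|\leq2n\mu$.
\end{proof}

\subsection{The main estimate}
Property (iv) is essential in the next proposition. On the cigar, the field $\nabla f$ satisfies (i)--(iii), but it is far from being a Killing field.

\begin{prop}\label{prop:L1}
The tensor $h$ of Proposition~\ref{prop:X} satisfies $E:=\int|h|_1w=\Ng$.
\end{prop}

\begin{proof}
By \eqref{eq:lich} and (ii), Lemma~\ref{lma:diss} applies with $\int|F|w=\Ng$. The exponential decay of $w$ justifies all integrations by parts below. The adjoint of $\Delta_f+R$ is $\Delta_{-f}$, and $|\Delta_{-f}w|\leq Cw/T$. Testing Lemma~\ref{lma:diss} against $w$ gives
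\begin{equation}\label{eq:diss}
\int|e|\,w+\int R\big(|h|_1-|u|\big)w\leq\frac CTE+\Ng .
\end{equation}

\begin{claim}\label{claim:1}
$\displaystyle\int\big(|h|_1-|u|\big)w\leq C\sqrt{\tau/T}\,E+\Ng$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:1}]
Let $\kappa=(\tau T)^{-1/2}$. The integral over $\{R>\kappa\}$ is controlled by \eqref{eq:diss}. For the rest, Lemma~\ref{lma:diss} gives $\Delta_f|h|_1\geq-R|h|_1-|F|_1$. So for $\tau\leq t\leq2\tau$,
\[
|h|_1\leq P_t|h|_1+\int_0^{2\tau}P_s\big(R|h|_1+|F|_1\big)\,ds .
\]
Average over $t$ and integrate against $w$ over $\{R\leq\kappa\}$. On this set $w\leq\kappa w/R$. By (iii) and Lemma~\ref{lma:weight},
\[
\int_{\{R\leq\kappa\}}|h|_1w\leq\kappa\int_0^{2\tau}\!\!\int R|h|_1\,P_s^*(w/R)\,ds+\Ng\leq C\kappa\tau E+\Ng .\qedhere
\]
\end{proof}

It remains to estimate $\int|u|w$. Put
\[
\varphi_0=w\operatorname{sgn}u,\qquad\varphi=Q_\sigma\varphi_0,\qquad\psi_t=P_tQ_{2\tau}\varphi .
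\]
By \eqref{eq:BE} and Lemma~\ref{lma:weight}, for $0\leq t\leq2\tau$,
\begin{equation}\label{eq:test}
|Q_t\varphi|\leq Cw,\qquad|\nabla Q_t\varphi|+|\nabla\psi_t|\leq C\sigma^{-1/2}w .
\end{equation}

\begin{claim}\label{claim:2}
$\displaystyle\int|u|\,w\leq\int u\,\psi_{2\tau}+C\big(\sigma/T+\sqrt{\tau/\sigma}\big)E+\Ng$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:2}]
We have $\frac d{dt}\int u\,Q_t\varphi_0=\int(e+\tr F)\,Q_t\varphi_0$. By \eqref{eq:diss},
\[
\int|u|\,w\leq\int u\varphi+C\frac\sigma TE+\Ng .
\]
Next, $\partial_t(P_tQ_t\varphi)=P_t(\Delta_f+\Delta_{-f})Q_t\varphi=2P_t\Delta Q_t\varphi$. Integrate by parts against the kernel $K$ and use \eqref{eq:fisher}:
\[
|P_t\Delta Q_t\varphi|\leq\Big(\frac n{2t}\,P_t|\nabla Q_t\varphi|^2\Big)^{1/2}\leq C(t\sigma)^{-1/2}w .
\]
Integrating over $[0,2\tau]$ gives $|\psi_{2\tau}-\varphi|\leq C\sqrt{\tau/\sigma}\,w$, and the claim follows.
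\end{proof}

\begin{claim}\label{claim:3}
$\displaystyle\int u\,\psi_{2\tau}\leq C\sqrt{\tau/\sigma}\,E+\Ng$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:3}]
Since $u=2\dv X$, we have $\int u\psi_{2\tau}=-2\int X\psi_{2\tau}$. The gradient of $\psi_t$ solves $\partial_t\nabla\psi_t=\Delta_f\nabla\psi_t$, so
\[
(\partial_t-\Delta_f)(X\psi_t)=-\langle h,\nabla^2\psi_t\rangle-\langle\Delta_fX,\nabla\psi_t\rangle .
\]
Apply Duhamel's formula on $[\tau,2\tau]$ and integrate over $M$. The initial term is negligible by (iv) and \eqref{eq:test}. The term containing $\Delta_fX$ is negligible by (ii). Thus
\[
\int|X\psi_{2\tau}|\leq\int|h|\int_0^\tau|\nabla^2\psi_{2\tau-s}|\,P_s^*1\,ds+\Ng .
\]
By Lemmas~\ref{lma:weight} and \ref{lma:hess}, the inner integral is at most
\[
C\big(\tau^{-1/2}+R^{1/2}\big)\sigma^{-1/2}w\cdot\min\{\tau,\sqrt{\tau/R}\}\leq C\sqrt{\tau/\sigma}\,w .\qedhere
\]
\end{proof}

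Since $\tau/\sigma\to0$ and $\sigma/T\to0$, the three claims give $E\leq\frac12E+\Ng$ for large $D$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:loops}]
By Proposition~\ref{prop:L1}, property (i) and interpolation, $|h|+|\nabla h|$ is negligible on $B(p,T)$. Hence on that ball
\begin{equation}\label{eq:transport}
\nabla^2_{V,V'}X+R(X,V)V'=\Ng
\end{equation}
for all unit vectors $V,V'$, since the left side is a combination of components of $\nabla h$.

Let $\theta=|X|(p)+|\nabla X|(p)$. Join $p$ by a minimizing geodesic to a point of $B(p,C\tau)$ where $|X|\geq\frac12$. Along it, multiply $X$ by a cutoff which vanishes near $p$ and equals $1$ after distance $1$. The result solves the Jacobi equation with zero initial data and a source of $L^1$ norm at most $C\theta+\Ng$. By Rauch's theorem, a Jacobi field that vanishes at a point of the geodesic, with unit derivative there, has length at most $s$ after distance $s$. Duhamel's formula gives $\frac12\leq C\tau(\theta+\Ng)$. So $\theta\geq D^{-1}$ for large $m$ and $D$.

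Fix $m$ large and let $D\to\infty$. By \eqref{eq:transport}, a subsequence of $X/\theta$ converges in $C^1_{loc}$ to a Killing field with non-zero $1$-jet at $p$. The isometry group is compact, so it contains a circle.
\end{proof}

\section{Collapse of the level sets in dimension four}\label{sec:collapse}

From now on $n=4$. We fix a large universal constant $A$ and write
\[
B_t(x)=B(z_t(x),A\sqrt t),\qquad\tfrac12B_t(x)=B(z_t(x),\tfrac A2\sqrt t).
\]
By Lemma~\ref{lma:center}, $A$ can be chosen with the following two properties, for large $t$ and $r$. If $d(x,x')\leq1$ and $|t-t'|\leq1$, then $z_{t'}(x')\in\frac12B_t(x)\subset B_{t'}(x')$. If $x\in\Omega_r$, then $\Phi_{r^2}(x)\in\frac12B_{r^2}(x)$.

\subsection{Limits of the level sets}
For $s>\inf f$, every non-constant flow line of $\nabla f$ meets $\Sigma_s=\{f=s\}$ exactly once, by convexity. So $\Sigma_s\times\R$ is diffeomorphic to $\R^4$ with at most one point removed. We use the flow lines to identify all the $\Sigma_s$ with one three-manifold $\Sigma$. It is simply connected, and $H_2(\Sigma)=0$. In particular it contains no embedded Klein bottle.

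Let $g_s$ be the induced metric and $\nn$ the unit normal. The metric $g_s$ is complete, and it has $\sec\geq0$ by the Gauss equation. Moreover
\begin{equation}\label{eq:gauss}
\partial_sg_s=2|\nabla f|^{-2}\Ric,\qquad R_{g_s}\geq R-2\Ric(\nn,\nn).
\end{equation}

Given $x_i\in M$ and $t_i\to\infty$, put
\[
g_i(\tau)=t_i^{-1}g_{f(x_i)+\tau t_i},\qquad\tau>0 .
\]
Let $z_i(\tau)\in\Sigma$ be the flow line through $z_{\tau t_i}(x_i)$, and let $z_i=z_i(1)$. Let $\tau$ range over a compact subset of $(0,\infty)$. By Lemma~\ref{lma:center}, $z_i(\tau)$ stays at bounded distance from $z_i$, and $|\nabla^j\Rm|=O(t_i^{-1-j/2})$ on bounded sets. On such sets $|\nabla f|\to1$, the second fundamental form is $O(t_i^{-1})$, and $\Ric(\nn,\nn)=O(t_i^{-3/2})$ by \eqref{eq:id}.

Consequently $(M,t_i^{-1}g,z_{\tau t_i}(x_i))$ is $(1+o(1))$-bi-Lipschitz to $(\Sigma,g_i(\tau),z_i(\tau))\times\R$ on bounded sets. On local covers, $g_i(\tau)$ subconverges to a backward Ricci flow with $\sec\geq0$. Constants in limit arguments may depend on the subsequence.

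Suppose that $v_i:=t_i^{-2}\vol B(z_{t_i}(x_i),\sqrt{t_i})\to0$. After passing to a subsequence, $(\Sigma,g_i(1),z_i)$ converges to a non-negatively curved space $\mathcal X$ of dimension $3-k$, with $k\geq1$. We recall what the theory of collapse with bounded curvature \cite{CFG,Fuk} gives for oriented three-manifolds; see also \cite{CGL}.

On balls whose radii tend to infinity there is a pure nilpotent Killing structure of positive rank. It is isometric for a metric that is $o(1)$-close to $g_i(1)$ in $C^\infty_{loc}$. Its principal orbits have dimension $k$ and diameter $o(1)$. Over compact subsets of the regular part of $\mathcal X$ they are the fibers of an almost Riemannian submersion with bounded second derivatives. If $\mathcal X$ is compact, the structure is a torus action, because $\Sigma$ is simply connected \cite{Rong}. If $k=1$, then $\mathcal X$ is an orbifold with only cone points and the orbits form a Seifert fibration. If $k=2$, the principal orbits are tori. The part over a neighborhood of an endpoint of $\mathcal X$ is then a solid torus or a twisted interval bundle over a Klein bottle.

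The next lemma is close to the analysis of collapsing Ricci flows by Chow--Glickenstein--Lu \cite{CGL}.

\begin{lma}\label{lma:models}
Suppose $v_i\to0$. After passing to a subsequence, the structure is an action of $T^k$, $k\in\{1,2\}$, on open sets $W_i\subset\Sigma$ which contain balls about $z_i$ of radii tending to infinity. One of the following holds.
\begin{enumerate}
\item[(I)] $W_i=\Sigma$ has bounded diameter. Moreover $t_i^2(R^2-2|\Ric|^2)\to0$ on the level sets $\Sigma_{f(x_i)+\tau t_i}$, locally uniformly in $\tau$.
\item[(II)] $W_i$ is a solid torus or the product of $T^2$ with an interval. The universal covers of $(W_i,g_i(\tau))$ converge smoothly to a flat flow or to $\R\times\mathrm{Cigar}$.
\end{enumerate}
\end{lma}

\begin{proof}
Suppose $\mathcal X$ is compact. Then $k\leq2$, since $\Sigma$ is simply connected. A closed simply connected three-manifold with $\sec\leq1$ and $\Ric\geq\delta>0$ has injectivity radius at least $c(\delta)$ \cite{BT}. So for each $\tau$ some local limit has a null direction of the Ricci tensor. By the strong maximum principle \cite{Ham}, applied along chains of balls, every local limit has such a direction everywhere. Its Ricci eigenvalues are then $0,R/2,R/2$. This gives (I).

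Suppose $\mathcal X$ is non-compact. If $k=1$, the Cohn-Vossen inequality shows that $\mathcal X$ is a cylinder, a M\"obius band, a plane with at most one cone point, or a plane with two cone points of order two. The second and the last cases would give a Klein bottle in $\Sigma$. If $k=2$, then $\mathcal X$ is a line, or a half-line with a solid torus over its end. So we can choose $W_i$ as stated, and the local actions are global on $W_i$.

The fundamental group of a principal orbit injects into $\pi_1(W_i)$ except in the half-line case. There the kernel is generated by the isotropy circle of the singular orbit. At unit distance from the singular orbit, this class has length bounded below. So the universal covers do not collapse, and they converge to a complete flow.

The group $\pi_1(W_i)$ is free abelian, and it contains a non-trivial element of small displacement. The powers of this element show that the limit has a non-compact isometry group. Hence the limit splits as $\R\times N^2$ \cite{CG}, and $N$ is non-compact because $\mathcal X$ is. Unit balls in a complete non-negatively curved surface have area bounded below \cite{CK}. So each time slice of $N$ has bounded curvature by \cite[Corollary 11.6]{Per}, and the curvature does not increase backward in time. A complete, non-compact, non-flat ancient flow of bounded curvature on a surface is the cigar \cite{Chu,DS}. This gives (II).
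\end{proof}

Fix a regular point of $\mathcal X$. The volume of the orbit over it is comparable to $v_i$. A short loop based on that orbit is homotopic, through short loops, to an orbit of a homomorphism $S^1\to T^k$ whose length is at most $C$ times that of the loop. The $1$-jet of the corresponding action field at that point is controlled by its length. So the same is true of its length on any fixed ball. Transporting the orbits along the flow lines and tightening them, we obtain the following facts for large $i$.
\begin{enumerate}
\item[(A)] A loop field $Z_i$ on $B_{t_i}(x_i)$ with $\|Z_i\|=o(\sqrt{t_i})$ extends to $B(z_{t_i}(x_i),A'\sqrt{t_i})$ for any fixed $A'$. The extension has norm at most $C(A')\|Z_i\|$.
\item[(B)] A non-trivial class in the principal orbit, of length $l_i=o(\sqrt{t_i})$ for $g$, gives a loop field on $B_{t_i}(x_i)$ of norm at most $Cl_i$. By Minkowski's theorem there is one of norm at most $C\sqrt{t_i}\,v_i^{1/k}$.
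\end{enumerate}

\subsection{The rate of collapse}
In the rest of this section $x_i=p$. Let
\[
v(t)=t^{-2}\vol B(z_t(p),\sqrt t),\qquad\lambda(t)=\inf\{\|Z\|:Z\text{ is a loop field on }B_t(p)\}.
\]

\begin{lma}\label{lma:rate}
If $M$ is not $\kappa$-non-collapsed for any $\kappa>0$, then $v(t)=O(t^{-1/2+\e})$ for every $\e>0$.
\end{lma}

\begin{proof}
Suppose $v(t_i)\geq c>0$ for some $t_i\to\infty$. By \eqref{eq:ell}, Lemma~\ref{lma:center}(a) and monotonicity, the reduced volume is then bounded below, uniformly in the base point and the scale. So $M$ is $\kappa$-non-collapsed by \cite[Section 7.3]{Per}. Hence $v(t)\to0$.

We apply Lemma~\ref{lma:growth} to $\sqrt t\,v(t)$. Its doubling hypothesis follows from the curvature bounds above. It remains to show, for a sequence as in Lemma~\ref{lma:models}, that
\begin{equation}\label{eq:vol}
\vol B_{g_i(\Lambda)}(z_i(\Lambda),\sqrt\Lambda)\leq C\Lambda\vol B_{g_i(1)}(z_i,1)
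\end{equation}
for each $\Lambda\geq2$ and all large $i$, with $C$ independent of $\Lambda$.

In case (I), let $V(s)=\int_{\Sigma_s}|\nabla f|$ and $J(s)=\int_{\Sigma_s}\langle\nabla R+R\nabla f,\nn\rangle$. By \eqref{eq:id}, $\dv(\nabla R+R\nabla f)=R^2-2|\Ric|^2$. So on $[t_i,\Lambda t_i]$,
\[
V'=\int_{\Sigma_s}\frac R{|\nabla f|}=J+o(t_i^{-1})V,\qquad J'=o(t_i^{-2})V .
\]
Since $J(t_i)\leq Ct_i^{-1}V(t_i)$, we get $V(\Lambda t_i)\leq C\Lambda V(t_i)$. This implies \eqref{eq:vol}, because the diameter of $g_i(1)$ is bounded.

In case (II), fix a lift $\tilde z_i$ of $z_i$. Let $N_i$ be the number of deck transformations that move $\tilde z_i$ by at most $2$. The covers do not collapse, so
\[
N_i\vol B_{g_i(1)}(z_i,1)\geq c .
\]
These transformations generate an infinite group. So for each integer $j\geq0$, some element moves $\tilde z_i$ by a distance in $[10j,10j+2]$. Taking products, we find at least $c\sqrt\Lambda N_i$ elements that move $\tilde z_i$ by at most $C\sqrt\Lambda$.

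For large $i$, each of these elements moves a lift of $z_i(\Lambda)$ by at most $C\sqrt\Lambda$ in the metric $g_i(\Lambda)$. For $\R\times\mathrm{Cigar}$, this holds because their limits act on $\R$ by translations, and the cigar has bounded circumference. For a flat limit it follows from
\begin{equation}\label{eq:drift}
d(z_i(\Lambda),z_i)\leq C\sqrt\Lambda ,
\end{equation}
which is Lemma~\ref{lma:center}(a) and (d) with $r=\sqrt{\Lambda t_i}$. Volume comparison in the cover now gives
\[
c\sqrt\Lambda\,N_i\vol B_{g_i(\Lambda)}(z_i(\Lambda),\sqrt\Lambda)\leq C\Lambda^{3/2},
\]
and \eqref{eq:vol} follows.
\end{proof}

\subsection{Excluding screw motions}

\begin{prop}\label{prop:dich}
Under the assumption of Lemma~\ref{lma:rate}, there is a sequence $S_i\to\infty$ such that either $\lambda(S_i)\leq S_i^{1/5}$ for all $i$, or $\diam\Sigma_{S_i}=O(\sqrt{S_i})$.
\end{prop}

\begin{proof}
Suppose not. Then $\lambda(t)>t^{1/5}$ for large $t$, and case (I) never occurs. By (B) and Lemma~\ref{lma:rate}, $k=1$ does not occur either. So every sequence $t_i\to\infty$ has a subsequence of one of three types. We describe them by the limit of the covers and of the normalized action fields.
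\begin{enumerate}
\item[(L)] $\mathcal X$ is a line. The limit is flat and the action fields are parallel.
\item[(C)] $\mathcal X$ is a half-line, and the limit is $\R\times\mathrm{Cigar}$.
\item[(F)] $\mathcal X$ is a half-line, and the limit is $\R\times\R^2$.
\end{enumerate}
In (C) and (F), the action fields are spanned by the translation $\partial_z$ of $\R$ and the rotation $\partial_\phi$ of the surface.

For large $t$, choose a point of $\Sigma_t$ within distance $3\sqrt t$ of the flow line through $z_t(p)$, and at distance at least $\sqrt t$ from the singular orbit if there is one. Let $U_t\cong T^2\times(0,1)$ be the ball of radius $\sqrt t/2$ about it. Equip $H_1(U_t;\R)$ with the stable norm of $g_t$. Along the subsequences above, this norm is comparable to the length of the corresponding action field. For $t\leq t'\leq2t$, the sets $U_t$ and $U_{t'}$ are isotopic in $\Sigma$. By compactness, the two norms are uniformly equivalent.

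Since $H_1(\Sigma)=H_2(\Sigma)=0$, the central torus of $U_t$ separates $\Sigma$, and one side is compact. By duality and the Mayer--Vietoris sequence, each side kills a primitive class, and these two classes $\mu_1,\mu_2$ form a basis of $H_1(U_t)$. Let $a(t)\leq b(t)$ be their norms. By (B),
\begin{equation}\label{eq:lower}
a(t)\geq c\,t^{1/5}.
\end{equation}

\begin{claim}\label{claim:ratio}
There is $c>0$ such that $a(t)\geq c\,b(t)$ for large $t$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:ratio}]
Let $\delta(t)$ be the distance from the shorter class to the line spanned by the longer one. In (L) and (C), the norms at $\Lambda t_i$ and at $t_i$ are comparable for large $i$, with a constant independent of $\Lambda$.

In (F), one class, say $\mu_1$, is the meridian of $W_i$ and corresponds to $2\pi\partial_\phi$. The other corresponds to
\begin{equation}\label{eq:mu}
2\pi\theta_i\,\partial_\phi+\zeta_i\,\partial_z ,
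\end{equation}
where $\zeta_i\to0$ because the area of the orbits tends to zero. By \eqref{eq:drift}, the rescaled distance from $U_{\Lambda t_i}$ to the axis is comparable to $\sqrt\Lambda$. So $\delta(\Lambda t_i)$ is comparable to $\sqrt{t_i}\,|\zeta_i|/\max\{1,|\theta_i|\}$, again with a constant independent of $\Lambda$.

Lemma~\ref{lma:growth} now gives $\delta(t)=O(t^\e)$. By \eqref{eq:lower}, $\delta/a=O(t^{-1/6})$. Thus the shorter class is a real multiple of the longer one, up to a relative error $O(t^{-1/6})$. The ratio of their lengths therefore changes by a factor $1+O(t^{-1/6})$ when the norm is replaced by a uniformly equivalent one. These errors are summable over dyadic scales, which proves the claim.
\end{proof}

\begin{claim}\label{claim:F}
Only type (F) occurs, and $|\theta_i|$ in \eqref{eq:mu} is bounded above and away from zero.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:F}]
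Let $\omega(t)=b(t)/\sqrt t$. In (C) and (F) the meridian has length comparable to $\sqrt{t_i}$. By Claim~\ref{claim:ratio}, $\omega(t_i)$ then stays in a compact subset of $(0,\infty)$. In (L) we have $b(2t_i)/b(t_i)\to1$. So there is $\eta>0$ such that
\[
b(2t)\leq2^{1/10}b(t)\qquad\text{whenever $t$ is large and }\omega(t)\notin[\eta,\eta^{-1}].
\]
If $\omega(t)<\eta$ for one large $t$, we can iterate this inequality forever, contradicting \eqref{eq:lower}. Hence $\omega\geq\eta$ for large $t$. The same inequality shows that $\omega$ is bounded above.

In (L) or (C) we would now have $\omega(\Lambda t_i)\leq C\Lambda^{-1/2}<\eta$ for large $\Lambda$ and $i$. So only (F) occurs. The bounds on $\theta_i$ follow from Claim~\ref{claim:ratio}.
\end{proof}

\begin{claim}\label{claim:compact}
$\Sigma$ is compact.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:compact}]
Take a sequence of type (F), and use the metric $g_i(1)$. For a fixed large $\rho$, the sphere $\partial B(z_i,\rho)$ has diameter $o(1)$. Suppose there is a ray from $z_i$. Any segment from $z_i$ to a point $q\notin B(z_i,2\rho)$ crosses that sphere within $o(1)$ of the ray. By Toponogov's theorem, the comparison angle at $z_i$ between $q$ and a far point of the ray is $o(1)$. The comparison angle at $q$ is therefore close to $\pi$. So $q$ is not a critical point of $d(z_i,\cdot)$.

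By the isotopy lemma, $B(z_i,3\rho)$ is homotopy equivalent to $\Sigma$, and so it is simply connected. But this ball lies in the solid torus $W_i$ and contains its core. This is a contradiction.
\end{proof}

Take any sequence of type (F), and let $\Gamma_i$ be the core of $W_i$. Consider the infinite cyclic cover of $\Sigma\setminus\Gamma_i$ given by the linking number with $\Gamma_i$. In a principal orbit, only the multiples of $\mu_2$ lift to closed curves. By \eqref{eq:mu} and Claim~\ref{claim:F}, the covers subconverge, away from $\Gamma_i$, to the product of $\R$ with a flat cone of positive angle.

So for every fixed $l\geq1$ and all large $i$, the balls of radius $l/2$ in the cover, centered at distance $l$ from $\Gamma_i$, have volume at least $cl^3$. Here $c$ does not depend on $l$. By Lemma~\ref{lma:petrunin}, the integral of the scalar curvature of $g_i(1)$ over $\{d(\cdot,\Gamma_i)\geq2l\}$ is at most $Cl^{-2}\vol(\Sigma,g_i(1))$. On the complement the curvature tends to zero. Since $l$ and the sequence were arbitrary,
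\begin{equation}\label{eq:average}
\fint_{\Sigma_s}R_{g_s}=o(s^{-1})\qquad\text{as }s\to\infty .
\end{equation}

Now let $I(s)=\int_{\Sigma_s}|\nabla f|^{-1}$. Since $\Sigma$ is compact and $|\nabla f|$ increases along flow lines, $|\nabla f|\geq c$ on $\{f\geq1\}$. Apply the divergence theorem to $\nabla f/|\nabla f|^2$. By \eqref{eq:gauss} and \eqref{eq:average},
\[
I'(s)=\int_{\Sigma_s}\frac{R-2\Ric(\nn,\nn)}{|\nabla f|^3}\leq o(s^{-1})\,I(s).
\]
So $\vol\Sigma_s=O(s^\e)$ for every $\e>0$. On the other hand, $\Sigma_s$ contains a minimizing segment of length $\sqrt s$ near $z_s(p)$, where $\Sigma_s$ is almost totally geodesic. The injectivity radius of $M$ is at least $1$, so $\vol\Sigma_s\geq c\sqrt s$. This contradiction proves the proposition.
\end{proof}

\section{Circle symmetry in dimension four}\label{sec:main}

It remains to carry a loop field from one large scale to the whole region of small curvature. A \emph{continuation} at $x$ is a family of loop fields $Z_t$ on $B_t(x)$, with $t$ in an interval, such that $Z_t=Z_{t'}$ on $\frac12B_t(x)$ whenever $|t-t'|\leq1$. All loop fields below have norm much smaller than $\sqrt t$. So unique continuation applies, and continuations can be concatenated.

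\begin{lma}\label{lma:step}
There are $\eta>0$ and $\Lambda_0$ with the following property. Let $x\in M$ and $t\geq\eta^{-1}$, and let $Z$ be a loop field on $B_t(x)$ with $\|Z\|\leq\eta\sqrt t$. Then for some $\Lambda\in[2,\Lambda_0]$ there is a continuation of $Z$ over $[t/\Lambda,t]$ whose members have norm at most $\Lambda^{1/100}\|Z\|$.
\end{lma}

\begin{proof}
Otherwise there are counterexamples $x_i,t_i,Z_i$ for $\eta=1/i$ and $\Lambda_0=i$. The loops force $v_i\to0$, so Lemma~\ref{lma:models} applies. We claim that there is $A'$ such that, for each fixed $\Lambda$ and all large $i$,
\begin{equation}\label{eq:up}
\Phi_{(1-\tau)t_i}\big(B_{\tau t_i}(x_i)\big)\subset B\big(z_{t_i}(x_i),A'\sqrt{t_i}\big)\qquad\text{for }\Lambda^{-1}\leq\tau\leq1 .
\end{equation}
In case (I), $f=f(x_i)+t_i+O(\sqrt{t_i})$ on the left side by Lemma~\ref{lma:center}(b) and (c). The level sets in this range have diameter $O(\sqrt{t_i})$, and \eqref{eq:up} follows. In case (II), the curvature of the limit is bounded uniformly in space and in $\tau$. So $B_{\tau t_i}(x_i)\subset\Omega_{c\sqrt{t_i}}$ with $c$ independent of $\Lambda$, and \eqref{eq:up} follows from Lemma~\ref{lma:center}(a) and (d).

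By (A), $Z_i$ extends to the ball of radius $2A'\sqrt{t_i}$ with norm at most $C\|Z_i\|$, where $C$ is independent of $\Lambda$. Move its loops by $\Phi_{-(1-\tau)t_i}$, which does not increase lengths, and tighten them. By unique continuation along the flow lines, the tightenings do not vanish, and they form a continuation over $[t_i/\Lambda,t_i]$. The norms are at most $C\|Z_i\|$. Choosing $\Lambda\geq2$ with $\Lambda^{1/100}\geq C$ gives a contradiction.
\end{proof}

\begin{prop}\label{prop:loops}
Let $M^4$ be a steady gradient soliton with $\sec\geq0$ and $\Ric>0$ which is not $\kappa$-non-collapsed for any $\kappa>0$. Then the hypothesis of Theorem~\ref{thm:loops} holds with $\alpha=0.43$ and $\beta=0.45$.
\end{prop}

\begin{proof}
Let $S=S_i$ be given by Proposition~\ref{prop:dich}, and pass to a subsequence as in Lemma~\ref{lma:models}. In the first alternative put $D=\sqrt S$. Then $B_S(p)$ carries a loop field $Z$ with $\|Z\|\leq2S^{1/5}$. In the second alternative put $D=S/2$. Then (B) and Lemma~\ref{lma:rate} give a loop field with $\|Z\|\leq S^{0.3}$. In both cases
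\begin{equation}\label{eq:room}
S^{1/100}\|Z\|=o(D^\alpha).
\end{equation}

For $y\in B(p,D)$ let $t(y)=S-f(y)\in[S/2,2S]$. There is a fixed $A'$ such that
\[
B_{t(y)}(y)\subset B(z_S(p),A'\sqrt S)\qquad\text{for all }y\in B(p,D).
\]
In the first alternative this follows from Lemma~\ref{lma:center}(a) and (d). In the second, Lemma~\ref{lma:center}(b) and (c) show that $z_{t(y)}(y)$ lies within $C\sqrt S$ of $\Sigma_S$, which has diameter $O(\sqrt S)$.

Extend $Z$ to this larger ball by (A), and restrict it to $B_{t(y)}(y)$. Let $r=D^\beta$. By \eqref{eq:room} we can apply Lemma~\ref{lma:step} repeatedly. This gives a continuation $Z_{y,t}$ at $y$, for $r^2\leq t\leq t(y)$, with
\[
\|Z_{y,t}\|\leq CS^{1/100}\|Z\|\leq D^\alpha .
\]
Suppose $d(y,y')\leq1$. The continuations at $y$ and $y'$ both start from restrictions of $Z$. Decrease $t$ in steps of size at most $1$ and use unique continuation. We find that $Z_{y,t}=Z_{y',t}$ on $\frac12B_t(y)$ whenever both are defined.

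Now let $y\in\Omega_r\cap B(p,D)$. Then $\Phi_{r^2}(y)\in\frac12B_{r^2}(y)$. By the last paragraph, the loop of $Z_{y,r^2}$ at $\Phi_{r^2}(y)$ depends continuously on $y$. Move it to $y$ by $\Phi_{-r^2}$ and tighten it. The flow line from $y$ to $\Phi_{r^2}(y)$ lies in $\Omega_r$, so the tightening does not vanish. We obtain a loop field on $\Omega_r\cap B(p,D)$ of norm at most $D^\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The Ricci tensor satisfies $\Delta_f\Ric+2\Rm(\Ric)=0$. Since $\sec\geq0$, the strong maximum principle \cite{Ham} shows that its kernel is parallel. So $M=\R^j\times M'$, where $M'$ is a point or a steady gradient soliton with $\Ric>0$.

If $j\geq2$, rotate the Euclidean factor. If $j=1$, then $M'$ is a three-dimensional steady gradient soliton with positive curvature. It is $O(2)$-symmetric by \cite{Lai2}.

Suppose $j=0$. If $M$ is $\kappa$-non-collapsed for some $\kappa>0$, then by \cite{Deng} it is the Bryant soliton or one of Lai's $\mathbb Z_2\times O(3)$-symmetric solitons. Otherwise Proposition~\ref{prop:loops} and Theorem~\ref{thm:loops} give the circle action.
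\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:eig}]
Here $M$ is diffeomorphic to $\R^4$, so Theorem~\ref{thm:main} applies. A critical point $o$ of $f$ is the unique maximum point of $R$, so the circle fixes it. The circle acts non-trivially on $T_oM$ and preserves the eigenspaces of $\Ric$. These cannot all be lines.
\end{proof}

\appendix

\section{A growth lemma}

\begin{lma}\label{lma:growth}
Let $q(t)>0$ be defined for large $t$, with $q(t')\leq Cq(t)$ for $t\leq t'\leq2t$. Suppose that every sequence $t_i\to\infty$ has a subsequence for which
\[
\sup_{\Lambda\geq2}\ \limsup_{i\to\infty}\frac{q(\Lambda t_i)}{q(t_i)}<\infty .
\]
Then $q(t)=O(t^\e)$ for every $\e>0$.
\end{lma}

\begin{proof}
There is $\Lambda_0$ such that every large $t$ admits some $\Lambda\in[2,\Lambda_0]$ with $q(\Lambda t)\leq\Lambda^\e q(t)$. Otherwise there would be $t_i\to\infty$ with $q(\Lambda t_i)>\Lambda^\e q(t_i)$ for all $\Lambda\in[2,i]$, contrary to the assumption. Iteration gives the estimate along a sequence of scales whose successive ratios lie in $[2,\Lambda_0]$. The doubling hypothesis covers the scales in between.
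\end{proof}

\section{Petrunin's estimate in a cover}

Petrunin \cite{Pet} proved that $\int_{B(x,1)}R\leq C(n)$ on any complete $n$-manifold with $\sec\geq-1$. We need a local form: if $\sec\geq0$ and the balls about $x$ of radius less than $\rho$ are relatively compact, then
\begin{equation}\label{eq:pet}
\int_{B(x,\rho/4)}R\leq C(n)\rho^{n-2}.
\end{equation}
To see this, let $\rho=1$. On $B(x,0.9)$, approximate $d^2(x,\cdot)$ by a smooth function $\xi$ with $|\nabla\xi|\leq C$ and $\nabla^2\xi\leq Cg$. Let $\chi$ be a fixed non-decreasing function which vanishes on $(-\infty,\frac18]$ and equals $-\log(\frac14-\xi)$ near $\frac14$. The metric $e^{2\chi(\xi)}g$ on $\{\xi<\frac14\}$ is complete and agrees with $g$ on $B(x,\frac14)$. It has $\sec\geq-C$ by the formula for conformal change. Petrunin's theorem then gives \eqref{eq:pet}.

\begin{lma}\label{lma:petrunin}
Let $\Sigma^3$ be a closed manifold with $\sec\geq0$, and let $\Gamma\subset\Sigma$ be an embedded circle. Let $\hat\Sigma$ be a normal cover of $\Sigma\setminus\Gamma$. Suppose that $\vol\hat B(\hat y,l/2)\geq c\,l^3$ for every $\hat y\in\hat\Sigma$ over a point at distance $l$ from $\Gamma$. Then
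\[
\int_{\{d(\cdot,\Gamma)\geq2l\}}R\leq C(c)\,l^{-2}\vol\Sigma .
\]
\end{lma}

\begin{proof}
Let $\rho=d(x,\Gamma)\geq2l$, and let $\hat x$ be a lift of $x$. The balls about $\hat x$ of radius less than $\rho$ are relatively compact. Lift a shortest segment from $x$ to $\Gamma$, and let $\hat y$ be its point at distance $\rho-l$ from $\hat x$. The ball $\hat B(\hat y,l/2)$ lies in an annulus about $\hat x$ of width $l$. So the Bishop--Gromov inequality gives
\[
\vol\hat B(\hat x,\rho/12)\geq C^{-1}\rho\,l^2 .
\]

Let $N$ be the number of deck transformations that move $\hat x$ by at most $\rho/6$. Lift $B=B(x,\rho/12)$ along minimizing geodesics from $x$. The $N$ translates of this lift are essentially disjoint, they cover $\hat B(\hat x,\rho/12)$, and they lie in $\hat B(\hat x,\rho/4)$. By \eqref{eq:pet},
\[
N\int_BR\leq C\rho,\qquad N\vol B\geq C^{-1}\rho\,l^2 .
\]
So $\int_BR\leq Cl^{-2}\vol B$. Summing over a Vitali subfamily of these balls proves the lemma.
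\end{proof}

\begin{thebibliography}{99}

\bibitem{AC} V. Apostolov and C. Cifarelli, \emph{Hamiltonian 2-forms and new explicit Calabi--Yau metrics and gradient steady K\"ahler--Ricci solitons on $\mathbb C^n$}, arXiv preprint (2023).

\bibitem{BGL} D. Bakry, I. Gentil and M. Ledoux, \emph{Analysis and geometry of Markov diffusion operators}, Springer, 2014.

\bibitem{Bam} R. H. Bamler, \emph{Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.

\bibitem{Bre} S. Brendle, \emph{Rotational symmetry of self-similar solutions to the Ricci flow}, Invent. Math. 194 (2013).

\bibitem{BT} Yu. D. Burago and V. A. Toponogov, \emph{On three-dimensional Riemannian spaces with curvature bounded above}, Math. Notes 13 (1973).

\bibitem{CCL} P.-Y. Chan, R. J. Conlon and Y. Lai, \emph{A family of K\"ahler flying wing steady Ricci solitons}, arXiv preprint (2024).

\bibitem{CLL} P.-Y. Chan, Y. Lai and M.-C. Lee, \emph{Higher-dimensional flying wing steady Ricci solitons}, arXiv preprint (2025).

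\bibitem{CFG} J. Cheeger, K. Fukaya and M. Gromov, \emph{Nilpotent structures and invariant metrics on collapsed manifolds}, J. Amer. Math. Soc. 5 (1992).

\bibitem{CG} J. Cheeger and D. Gromoll, \emph{On the structure of complete manifolds of nonnegative curvature}, Ann. of Math. 96 (1972).

\bibitem{CGL} B. Chow, D. Glickenstein and P. Lu, \emph{Collapsing sequences of solutions to the Ricci flow on 3-manifolds with almost nonnegative curvature}, Math. Z. 254 (2006).

\bibitem{Chu} S.-C. Chu, \emph{Type II ancient solutions to the Ricci flow on surfaces}, Comm. Anal. Geom. 15 (2007).

\bibitem{CK} C. B. Croke and H. Karcher, \emph{Volumes of small balls on open manifolds: lower bounds and examples}, Trans. Amer. Math. Soc. 309 (1988).

\bibitem{DS} P. Daskalopoulos and N. Sesum, \emph{Eternal solutions to the Ricci flow on $\R^2$}, Int. Math. Res. Not. (2006).

\bibitem{Deng} Y. Deng, \emph{Classification of four-dimensional $\kappa$-noncollapsed steady gradient Ricci solitons with nonnegative sectional curvature}, arXiv:2611.39905.

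\bibitem{Fang1} H. Fang, \emph{$O(3)$-symmetry of four-dimensional steady Ricci solitons}, arXiv:2610.36563.

\bibitem{Fang2} H. Fang, \emph{Symmetry and uniqueness of four-dimensional steady Ricci solitons}, arXiv:2612.01639.

\bibitem{Fuk} K. Fukaya, \emph{A boundary of the set of the Riemannian manifolds with bounded curvatures and diameters}, J. Differential Geom. 28 (1988).

\bibitem{GV} V. Gelfreich and A. Vieiro, \emph{Interpolating vector fields for near identity maps and averaging}, Nonlinearity 31 (2018).

\bibitem{Ham} R. S. Hamilton, \emph{Four-manifolds with positive curvature operator}, J. Differential Geom. 24 (1986).

\bibitem{HN} H.-J. Hein and A. Naber, \emph{New logarithmic Sobolev inequalities and an $\e$-regularity theorem for the Ricci flow}, Comm. Pure Appl. Math. 67 (2014).

\bibitem{Lai1} Y. Lai, \emph{A family of 3D steady gradient solitons that are flying wings}, J. Differential Geom. 126 (2024).

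\bibitem{Lai2} Y. Lai, \emph{$O(2)$-symmetry of 3D steady gradient Ricci solitons}, arXiv:2205.01146.

\bibitem{Per} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{Pet} A. Petrunin, \emph{An upper bound for the curvature integral}, St. Petersburg Math. J. 20 (2009).

\bibitem{Rong} X. Rong, \emph{On the fundamental groups of manifolds of positive sectional curvature}, Ann. of Math. 143 (1996).

\bibitem{Sha} V. A. Sharafutdinov, \emph{The radius of injectivity of a complete open manifold of nonnegative curvature}, Dokl. Akad. Nauk SSSR 231 (1976).

\end{thebibliography}

\end{document}
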